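\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vx}{\boldsymbol{x}}
\newcommand{\vy}{\boldsymbol{y}}
\newcommand{\vs}{\boldsymbol{s}}
\newcommand{\vD}{\boldsymbol{D}}
\newcommand{\vF}{\boldsymbol{F}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\veta}{\boldsymbol{\eta}}
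\newcommand{\one}{\boldsymbol{1}}
\newcommand{\Fs}{\vF^{\vs}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\tdeg}{tdeg}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ev}{ev}

\title{Single-exponential bounds for Bernstein--Sato\\ functional equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Bernstein--Sato polynomial of a polynomial $f$ is the monic polynomial $b_f(s)$ of least degree for which an equation $P f^{s+1}=b_f(s)f^s$ holds with a differential operator~$P$. It is a basic invariant of singularities and an input to many algorithms for D-modules. The known general algorithms for it use non-commutative Gr\"obner bases, and the bounds available for them are at least double-exponential in the number of variables. We prove that if $f$ has degree $d$ in $n$ variables, then $P$ can be chosen of total degree at most $21(d+2)^{2n+2}$, and that the annihilator of $f^s$ is generated by operators obeying the same bound. No assumption is made on the singularities of~$f$. It follows that $b_f$, $P$, and the annihilator can be computed in deterministic single-exponential time. Examples show that the degree bound cannot be lowered below $(d-2)^n$.
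\end{abstract}

\section{Introduction}\label{sec:intro}

Bernstein--Sato polynomials play a role in several areas. In analysis, they locate the poles of complex powers of a polynomial~\cite{Bernstein}. In birational geometry, their largest root gives the log canonical threshold~\cite{Kollar}. In computer algebra, they are the first step of the standard algorithms for localization, local cohomology, and de Rham cohomology~\cite{Oaku,OakuTakayama,Walther}.

Bernstein~\cite{Bernstein} proved in 1972 that every non-zero polynomial $f$ in $x_1,\dots,x_n$ satisfies a functional equation
\[
P\,f^{s+1}=b(s)\,f^s ,
\]
where $b\neq0$ and $P$ is a differential operator whose coefficients are polynomials in $x_1,\dots,x_n,s$. The monic $b$ of least degree is the \emph{Bernstein--Sato polynomial} $b_f$ (Definition~\ref{def:bs}). In 1976, Kashiwara~\cite{Kashiwara} showed that its roots are negative rational numbers. The first algorithm valid for every $f$ was given by Oaku~\cite{Oaku} in 1997. It has since been improved and extended many times, for instance in \cite{BrianconMaisonobe,ALM,LevandovskyyMartin,GLLM}. These algorithms rest on Gr\"obner bases in Weyl algebras or related rings, and many of them begin by computing the annihilator of~$f^s$.

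The question studied here is how large the operator $P$ and the generators of this annihilator have to be, and how long it takes to find them and $b_f$, in terms of $n$ and $d=\deg f$. Lyubeznik~\cite{Lyubeznik} proved that only finitely many polynomials $b_f$ occur for given $n$ and~$d$, and Leykin~\cite{Leykin} showed how to list them. Gago-Vargas, Hartillo-Hermoso, and Ucha-Enr\'{\i}quez~\cite{GHU} analyzed the two main methods for the annihilator and obtained double-exponential bounds. The general bounds for linear systems and Gr\"obner bases over Weyl algebras are double-exponential too~\cite{Grigoriev,AschenbrennerLeykin}, as they must be already in the commutative case~\cite{MayrMeyer}. To our knowledge, no single-exponential bound was known for $P$, for the annihilator, or for the cost of computing~$b_f$.

Our main result is that total degree $21(d+2)^{2n+2}$ suffices both for $P$ and for generators of the annihilator (Theorem~\ref{thm:main}). Linear algebra then finds these operators and $b_f$ in $(d+2)^{O(n^2)}$ arithmetic operations (Corollary~\ref{cor:algo}). The degree of $b_f$, and hence that of~$P$, can be at least $(d-2)^n$ (Proposition~\ref{prop:lower}). So the exponent in our degree bound is asymptotically within a factor two of the best possible.

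Single-exponential bounds also appear in the work of Chen, Chyzak, Ma, and Zhu~\cite{CCMZ} on diagonals of D-finite series, which builds on that of Lipshitz~\cite{Lipshitz}. They show that the double-exponential growth caused by successive eliminations disappears when all variables are treated in one step. A dimension count in an explicit filtration produces a relation involving commuting auxiliary derivations, and these derivations are then removed by extracting a coefficient. Our proof has a similar extraction step, with auxiliary operators $y_i=D_i+(Q\vx)_i$ for a generic symmetric matrix~$Q$.

A dimension count yields only \emph{some} relation, whereas $b_f$ is defined by a minimality property. We therefore use the count to bound a rank, and we control the minimal relations by a second result, a degree bound for the determinants that occur in Cramer's rule (Theorem~\ref{thm:det}). It comes from an exact formula, \eqref{eq:fuchs}, in which the roots of the functional equation appear with a favorable sign.

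Several ingredients of this second result have precedents. Determinants of period matrices were expressed through Gamma factors and critical values by Varchenko~\cite{Varchenko} and by Loeser and Sabbah~\cite{LoeserSabbah}. Our formula plays the role that Fuchs' relation plays in degree bounds for factors of ordinary differential operators~\cite{BRS}. Its proof uses an algebraic form of the first correction term in the method of stationary phase. The extraction of coefficients by commutators is a quantitative version of the usual proof that the Weyl algebra is simple.

Section~\ref{sec:prelim} fixes notation and states the two theorems on D-modules that we use. Section~\ref{sec:det} proves the determinant bound for homogeneous polynomials. Section~\ref{sec:bounds} derives the bounds for an arbitrary polynomial, the algorithm, and the lower bound.

\section{Differential operators and functional equations}\label{sec:prelim}

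Let $K$ be a field of characteristic zero. We write $\bW_n(K)$ for the Weyl algebra generated over $K$ by $\vx=x_1,\dots,x_n$ and $\vD=D_1,\dots,D_n$, where $D_i=\partial/\partial x_i$. Adjoining a central variable $s$ gives $\bW_n(K)[s]$. The \emph{total degree} $\tdeg P$ of an operator is the largest value of $|a|+|\gamma|+c$ among its monomials $\vx^a\vD^\gamma s^c$.

For non-constant $f\in K[\vx]$, the free $K[\vx,s,1/f]$-module on a symbol $f^s$ is a faithful left $\bW_n(K)[s]$-module under
\[
D_i(gf^s)=\bigl(D_i(g)+s\,g\,D_i(f)/f\bigr)f^s .
\]
We write $f^{s+k}$ for $f^kf^s$.

\begin{definition}\label{def:bs}
The \emph{Bernstein--Sato polynomial} $b_f$ is the monic generator of the ideal of all $b\in K[s]$ such that $b f^s\in\bW_n(K)[s]f^{s+1}$. The \emph{annihilator} $\Ann f^s$ is the left ideal of all $P\in\bW_n(K)[s]$ such that $Pf^s=0$.
\end{definition}

Our proof for one polynomial goes through the analogous construction for two polynomials, so we set it up for any number of them.

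\begin{notation}\label{not:multi}
Let $F_1,\dots,F_r\in\bC[x_1,\dots,x_m]$ be non-constant, with product~$\Pi$. Let $\vs=s_1,\dots,s_r$ and $\Fs=F_1^{s_1}\cdots F_r^{s_r}$. Set
\[
\cA:=\bW_m(\bC)[\vs],\qquad M:=\bC[\vx,\vs,1/\Pi]\,\Fs,\qquad N:=\cA\,\Fs\subseteq M .
\]
Let $\one_j$ be the $j$th unit vector and $\one=(1,\dots,1)$. The \emph{shift} $t_j$ is the bijection of $M$ given by
\[
t_j\bigl(g(\vx,\vs)\Fs\bigr)=g(\vx,\vs+\one_j)\,F_j\,\Fs .
\]
It commutes with $\vx$ and $\vD$, and $t_jN=\cA\,F_j\Fs\subseteq N$.
\end{notation}

The next two theorems are often stated for analytic germs. The algebraic versions below follow by faithful flatness; see also~\cite{BVWZ}.

\begin{theorem}[Sabbah~\cite{Sabbah}, Gyoja~\cite{Gyoja}]\label{thm:SG}
There is a polynomial $b_{\vF}(\vs)$ with $b_{\vF}\Fs\in\cA\,\vF^{\vs+\one}$ that is a finite product of factors $\ell(\vs)+\alpha$, where each $\ell$ is a non-zero linear form with coefficients in $\bN$ and each $\alpha$ is a positive rational number.
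\end{theorem}

\begin{theorem}[Kashiwara~\cite{Kashiwara}, Kashiwara--Kawai~\cite{KK}; see also \cite{BMM,Maisonobe}]\label{thm:KK}
Give order $0$ to the $x_i$ and order $1$ to the $D_i$ and the~$s_j$. The common zero set in $\bC^{2m+r}$ of the principal symbols of the operators in $\cA$ that annihilate $\Fs$ is the closure $\Gamma$ of
\[
\Bigl\{(\vx,\vxi,\vs)\ \Big|\ \Pi(\vx)\neq0,\quad \xi_i=\sum_j s_j\,D_i(F_j)/F_j\ \text{ for all } i\Bigr\}.
\]
Moreover, $\Gamma\cap\{\vs=0\}$ is Lagrangian in $\bC^{2m}$. In particular, it has dimension~$m$.
\end{theorem}

We will also use the following elementary fact twice.

\begin{lemma}\label{lem:bezout}
If univariate polynomials $p_1,\dots,p_q$ over a field have degree at most $k$ and greatest common divisor $g\neq0$, then $g=\sum_i a_ip_i$ with $\deg a_i\leq k$ for all~$i$.
\end{lemma}

\begin{proof}
Assume $p_1\neq0$. In any B\'ezout identity, replace $a_2,\dots,a_q$ by their remainders modulo $p_1$ and adjust~$a_1$. Then $\deg(a_1p_1)\leq\deg p_1+k$.
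\end{proof}

\section{Determinant theorem in the homogeneous case}\label{sec:det}

In this section we use Notation~\ref{not:multi} and assume that each $F_j$ is homogeneous, of degree~$d_j$. Put $d_{\vF}:=d_1+\dots+d_r$.

Give \emph{weight} $1$ to the $x_i$ and $D_i$, and weight $2$ to the~$s_j$. A non-zero element $g$ of the field $\cF:=\bC(\vx,\vs)$ expands uniquely as a series of weighted-homogeneous rational functions of decreasing weights, which we call its \emph{components}. We write $\ini g$ for the first component and $\wt g$ for its weight, and we set $\wt0=-\infty$. For $u=g\Fs\in M$, we put $\ini u:=\ini g$ and $\wt u:=\wt g$.

Given a symmetric matrix $Q\in\bC^{m\times m}$, define
\[
y_i:=D_i+(Q\vx)_i\in\cA,\qquad \eta_i:=(Q\vx)_i+\sum_j s_j\frac{D_i(F_j)}{F_j}\in\cF .
\]
The substitution $D_i\mapsto y_i$ is an automorphism of $\cA$, because $Q$ is symmetric. Hence $R:=\bC[\vy,\vs]$ is a commutative polynomial ring, every element of $\cA$ is uniquely a sum $\sum_a\rho_a\vx^a$ with $\rho_a\in R$, and
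\begin{equation}\label{eq:comm}
\rho\,x_i-x_i\,\rho=\partial\rho/\partial y_i\qquad\text{for }\rho\in R .
\end{equation}
Let $E$ be the fraction field of~$R$. We define components, $\ini$, and $\wt$ on $E$ by giving weight $1$ to the $y_i$ and weight $2$ to the~$s_j$.

Suppose that $N$ is a finitely generated torsion-free $R$-module of rank~$e$, and put $V:=E\otimes_RN$. Since $R$ is factorial, there is an alternating $E$-multilinear form $[u_1,\dots,u_e]$ on~$V$, unique up to a constant, whose values on $N^e$ lie in $R$ and have no common factor. We call it the \emph{normalized determinant}.

\begin{theorem}[Determinant Theorem]\label{thm:det}
There is a symmetric matrix $Q$ for which $N$ is a finitely generated torsion-free $R$-module of rank $e$, with $1\leq e\leq(d_{\vF}+1)^m$, and
\[
\wt\,[u_1,\dots,u_e]\ \leq\ \wt u_1+\dots+\wt u_e+\frac{e\,d_{\vF}}2
\qquad\text{for all }u_1,\dots,u_e\in N .
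\]
\end{theorem}

The proof occupies the rest of the section. We first choose $Q$ and bound~$e$. We then compute the action of the $x_i$ and the $t_j$ on $\bigwedge^eV$ in two ways and compare the results.

\subsection{Choosing the subring and bounding the rank}

Besides the weight, we use the grading of $\cA$ and $M$ in which $x_i$ has degree $1$, $D_i$ has degree $-1$, and $s_j$ and $\Fs$ have degree~$0$. Its homogeneous elements are called \emph{$\vx$-homogeneous}.

\begin{lemma}\label{lem:noether}
There is a symmetric matrix $Q$ such that $\veta,\vs$ are algebraically independent and $N$ is a finitely generated $R$-module of rank $e=[\cF:\bC(\veta,\vs)]$.
\end{lemma}

\begin{proof}
Filter $\cA$ by weight and give $N=\cA\Fs$ the quotient filtration. Then $\gr N=\bC[\vx,\vxi,\vs]/\mathfrak a$, where $\mathfrak a$ is spanned by the top-weight parts of the annihilators of~$\Fs$. The annihilator is spanned by $\vx$-homogeneous operators. In such an operator of degree~$\nu$, a monomial $\vx^a\vD^\gamma\vs^c$ has weight $\nu+2(|\gamma|+|c|)$. So the top-weight part is the principal symbol of Theorem~\ref{thm:KK}, and the zero set of $\mathfrak a$ is~$\Gamma$.

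The variety $\Gamma$ is irreducible of dimension $m+r$, with function field~$\cF$. The ideal $\mathfrak a$ contains the polynomials $\Pi\xi_i-\sum_js_j(\Pi/F_j)D_i(F_j)$. Hence $\gr N$ is reduced where $\Pi\neq0$.

The set $\Gamma_0:=\Gamma\cap\{\vs=0\}$ is a cone of dimension $m$ in~$\bC^{2m}$. For a non-zero point $(\vx,\vxi)$, the symmetric matrices with $\vxi+Q\vx=0$ form an affine space of codimension $m$ if $\vx\neq0$, and there are none if $\vx=0$. The lines in $\Gamma_0$ form a family of dimension $m-1$. Hence a generic $Q$ satisfies $\Gamma_0\cap\{\vxi+Q\vx=0\}=\{0\}$.

For such a $Q$, the quotient of $\gr N$ by $(\vxi+Q\vx,\vs)$ has finite dimension. By the graded Nakayama lemma, $\gr N$ is finitely generated over~$R$. So the map $(\vxi+Q\vx,\vs)\colon\Gamma\to\bC^{m+r}$ is finite, and it is surjective because the dimensions agree. On function fields it sends $y_i$ to~$\eta_i$. Thus $\veta,\vs$ are algebraically independent, and $E\otimes_R\gr N=\cF$ by generic reducedness. Lifts of homogeneous generators of $\gr N$ generate $N$ compatibly with the filtration. The two modules then have the same Hilbert function, hence the same rank.
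\end{proof}

We fix such a $Q$ and identify $E$ with the subfield $\bC(\veta,\vs)$ of~$\cF$. This identification respects components, because each $\eta_i$ is homogeneous of weight~$1$. We have
\begin{equation}\label{eq:y-action}
y_i(g\Fs)=\bigl(\eta_ig+D_i(g)\bigr)\Fs ,
\end{equation}
and $\wt D_i(g)\leq\wt g-1$. It follows that
\begin{equation}\label{eq:initial}
\ini(\rho u)=\ini(\rho)\ini(u)\qquad\text{for non-zero }\rho\in R,\ u\in M .
\end{equation}
In particular, $M$ is torsion-free over~$R$. Shifting Theorem~\ref{thm:SG} gives
\begin{equation}\label{eq:shifted}
b_{\vF}(\vs-k\one)\,\vF^{\vs-k\one}\in\cA\,\vF^{\vs-(k-1)\one}\qquad(k\in\bZ).
\end{equation}
So $M/N$ is a torsion module, and $M\subseteq V$.

Since $\cF=E[\vx]$, we can choose monomials $\vx^{a_1},\dots,\vx^{a_e}$ that form a basis of $\cF$ over~$E$. Put $v_k:=\vx^{a_k}\Fs$ and $w_k:=|a_k|$.

\begin{lemma}\label{lem:orth}
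The $v_k$ form a basis of~$V$. If $u\in M$ equals $\sum_k\rho_kv_k$ with $\rho_k\in E$, then $\wt\rho_k\leq\wt u-w_k$ for all~$k$. Likewise, any $g_1,\dots,g_e\in\cF$ with $\ini g_k=\vx^{a_k}$ form a basis of $\cF$ over~$E$, and $g=\sum_k\rho_kg_k$ implies $\wt\rho_k\leq\wt g-w_k$.
\end{lemma}

\begin{proof}
Let $\rho_1,\dots,\rho_e\in R$ be not all zero. The sum of the terms $\ini(\rho_k)\vx^{a_k}$, over the indices $k$ that maximize $\wt\rho_k+w_k$, is non-zero by the choice of the monomials. By~\eqref{eq:initial}, both $\sum_k\rho_kv_k$ and $\sum_k\rho_kg_k$ therefore have weight $\max_k(\wt\rho_k+w_k)$. All claims follow after clearing denominators.
\end{proof}

The rank is bounded by the counting argument of \cite{Bernstein,Lipshitz,CCMZ}.

\begin{lemma}\label{lem:count}
We have $e\leq(d_{\vF}+1)^m$.
\end{lemma}

\begin{proof}
Let $w=\max_kw_k$ and $p\in\bN$. The elements $\vy^\gamma v_k$ with $|\gamma|\leq p$ are linearly independent over $\bC(\vs)$. By \eqref{eq:y-action} and induction on~$p$, each of them has the form $g\,\Pi^{-p}\Fs$, where $g$ is a polynomial of degree at most $p(d_{\vF}+1)+w$ in~$\vx$. Hence
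\[
e\binom{p+m}{m}\leq\binom{p(d_{\vF}+1)+w+m}{m}.
\]
Let $p$ tend to infinity.
\end{proof}

\subsection{The action on the top exterior power}

By~\eqref{eq:comm}, $x_i$ extends to $V$ with the rule $x_i(\rho v)=\rho\,x_iv-(\partial\rho/\partial y_i)v$. It then acts on $\bigwedge^eV$ by the Leibniz rule. The shift $t_j$ extends to $V$ with the rule $t_j(\rho v)=\rho(\vy,\vs+\one_j)\,t_jv$, and it acts on $\bigwedge^eV$ factor by factor. Define $\omega\in\bigwedge^eV$ and $\varphi_i,c_j\in E$ by
\[
u_1\wedge\dots\wedge u_e=[u_1,\dots,u_e]\,\omega,\qquad x_i\,\omega=\varphi_i\,\omega,\qquad t_j\,\omega=c_j\,\omega .
\]

\begin{lemma}\label{lem:omega}
Each $\varphi_i$ lies in~$R$. Each $c_j$ is a greatest common divisor of the values of the normalized determinant on $(t_jN)^e$, and
\begin{equation}\label{eq:cj}
c_j=\kappa_j\prod_{k=1}^{n_j}\bigl(\ell_{jk}(\vs)+\alpha_{jk}\bigr),
\end{equation}
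where $\kappa_j\in\bC^*$ and every $\ell_{jk}+\alpha_{jk}$ is one of the factors in Theorem~\ref{thm:SG}.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be a prime of $R$ of height one. Then $N_{\mathfrak p}$ is free over the discrete valuation ring~$R_{\mathfrak p}$, it is stable under~$x_i$, and $\bigwedge^eN_{\mathfrak p}=R_{\mathfrak p}\,\omega$. So $\varphi_i\in R_{\mathfrak p}$ for all such $\mathfrak p$, which gives $\varphi_i\in R$.

Next, $[t_ju_1,\dots,t_ju_e]$ is $c_j$ times the shift of $[u_1,\dots,u_e]$. For $u_1,\dots,u_e$ ranging over~$N$, these shifts have no common factor, and the products lie in $R$ because $t_jN\subseteq N$. So $c_j\in R$ is the stated greatest common divisor. Finally, $b_{\vF}$ is central in $\cA$, so $b_{\vF}N\subseteq t_jN$. Hence $c_j$ divides $b_{\vF}^e\,[u_1,\dots,u_e]$ for all $u_k\in N$, and so it divides~$b_{\vF}^e$.
\end{proof}

\subsection{A first-order comparison with the field $\cF$}

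In the remainder of Section~\ref{sec:det}, the symbol $O(p)$ denotes an element of $\cF$ of weight at most~$p$. For a derivation $\vartheta$, we write $\vartheta\log g$ for $\vartheta(g)/g$.

The derivations $\partial/\partial y_i$ and $\partial/\partial s_j$ of $E$ extend uniquely to commuting derivations $\delta_i$ and $\sigma_j$ of~$\cF$. We keep $D_i$ and $\partial_{s_j}$ for the partial derivatives in the coordinates $\vx,\vs$. The matrix $H:=(D_i(\eta_k))_{i,k}$ is symmetric and invertible, and its entries are homogeneous of weight~$0$. Put $J:=\det H$. The chain rule gives
\begin{equation}\label{eq:chain}
D_i=\sum_kH_{ik}\,\delta_k,\qquad \partial_{s_j}=\sigma_j+\sum_k(D_k\log F_j)\,\delta_k .
\end{equation}
So $\delta_i$ and $\sigma_j$ are homogeneous of weights $-1$ and~$-2$. Define
\[
L:=-\frac12\sum_{k,l}H_{kl}\,\delta_k\delta_l,\qquad \Phi\colon M\to\cF,\quad \Phi(g\Fs):=g+L(g).
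\]
The operator $L$ has weight $-2$, so $\ini\Phi(u)=\ini u$.

\begin{lemma}\label{lem:wkb}
Let $u\in M$ have weight at most $p$, and let $\rho\in R$. Then
\begin{align}
\Phi(\rho u)&=\rho\,\Phi(u)+O(p+\wt\rho-4),\label{eq:wkb1}\\
\Phi(x_iu)&=\bigl(x_i-\delta_i+\tfrac12\,\delta_i\log J\bigr)\Phi(u)+O(p-3),\label{eq:wkb2}\\
\Phi(t_ju)&=F_j\cdot\bigl(1+\sigma_j+\tfrac12\,\sigma_j\log(F_j/J)\bigr)\Phi(u)+O(p+d_j-4),\label{eq:wkb3}
\end{align}
where the logarithmic derivatives act by multiplication.
\end{lemma}

\begin{proof}
Write $u=g\Fs$. By \eqref{eq:chain} and the symmetry of $H$, every $h\in\cF$ satisfies
\begin{equation}\label{eq:Lprod}
L(hg)=h\,L(g)-\sum_lD_l(h)\,\delta_l(g)+L(h)\,g .
\end{equation}
For $h=\eta_i$, this reads $L(\eta_ig)=\eta_iL(g)-D_i(g)$. With \eqref{eq:y-action}, it gives
\[
\Phi(y_iu)=\eta_i\Phi(u)+L(D_i(g))=\eta_i\Phi(u)+O(p-3).
\]
Also, $\Phi$ commutes with multiplication by~$s_j$. Induction on monomials proves~\eqref{eq:wkb1}.

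The matrix $G:=H^{-1}=(\delta_k(x_l))_{k,l}$ is symmetric. Hence $\delta_k\delta_l(x_i)=\delta_k\delta_i(x_l)=\delta_i(G_{kl})$, and
\[
L(x_i)=-\tfrac12\tr\bigl(H\,\delta_i(G)\bigr)=\tfrac12\,\delta_i\log J .
\]
Now take $h=x_i$ in \eqref{eq:Lprod} and use $g=\Phi(u)+O(p-2)$ in its last two terms. This proves~\eqref{eq:wkb2}.

Apply the second identity in \eqref{eq:chain} to $x_l$ and use the symmetry of~$G$. The result is $\delta_l\log F_j=-\sigma_j(x_l)$. Therefore
\[
\frac{\delta_k\delta_l(F_j)}{F_j}=-\sigma_j(G_{kl})-(\delta_k\log F_j)\,\sigma_j(x_l),
\]
and so
\[
\frac{L(F_j)}{F_j}=\tfrac12\tr\bigl(H\,\sigma_j(G)\bigr)+\tfrac12\sum_l(D_l\log F_j)\,\sigma_j(x_l)=\tfrac12\,\sigma_j\log(F_j/J).
\]
By Taylor's formula, $t_ju=F_j\,(g+\partial_{s_j}(g)+O(p-4))\,\Fs$. Taking $h=F_j$ in \eqref{eq:Lprod} gives
\[
\frac{\Phi(t_ju)}{F_j}=\Phi(u)+\partial_{s_j}(g)-\sum_l(D_l\log F_j)\,\delta_l(g)+\frac{L(F_j)}{F_j}\,g+O(p-4).
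\]
By \eqref{eq:chain}, the second and third terms add up to $\sigma_j(g)$. Substituting $g=\Phi(u)+O(p-2)$ proves~\eqref{eq:wkb3}.
\end{proof}

We can now compare the two descriptions.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The claims on $N$ and $e$ follow from Lemmas \ref{lem:noether} and~\ref{lem:count} and from~\eqref{eq:initial}. Put $\Delta:=[v_1,\dots,v_e]\in R$. By Lemma~\ref{lem:orth}, the determinant of $u_1,\dots,u_e$ in the basis $(v_k)$ has weight at most $\sum_k\wt u_k-\sum_kw_k$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\wt\Delta-\sum_kw_k\leq e\,d_{\vF}/2 .
\end{equation}

Put $g_k:=\Phi(v_k)$. By Lemma~\ref{lem:orth}, these elements form a basis of $\cF$ over~$E$. Clearing denominators and using \eqref{eq:wkb1} and Lemma~\ref{lem:orth}, we find for $u\in M$ and $\rho_l\in E$ that
\begin{equation}\label{eq:transfer}
u=\sum_l\rho_lv_l\quad\Longrightarrow\quad\Phi(u)=\sum_l\rho_lg_l+O(\wt u-4).
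\end{equation}

Let $\Tr$ and $\Nm$ be the trace and the norm of $\cF/E$. They commute with the weighted scaling action of~$\bC^*$. So they map a homogeneous element of weight $p$ to homogeneous elements of weights $p$ and~$ep$, respectively. Define
\[
\Theta:=\frac{\det\bigl(\Tr(g_kg_l)\bigr)_{k,l}}{\Nm J},\qquad \Psi:=\frac{\Delta^2}{\Theta},\qquad\psi:=\ini\Psi .
\]
The first component of the numerator of $\Theta$ is the discriminant of the basis $(\vx^{a_k})$. This discriminant is non-zero and has weight $2\sum_kw_k$. Hence
\begin{equation}\label{eq:wtpsi}
\wt\psi=2\Bigl(\wt\Delta-\sum_kw_k\Bigr).
\end{equation}

Let $\vartheta$ be one of the $\delta_i$ or~$\sigma_j$. It commutes with $\Tr$, and $\Tr(\vartheta\log h)=\vartheta\log\Nm h$ for $h\neq0$. Differentiating the discriminant thus shows that, for $S_{lk}\in E$,
\begin{equation}\label{eq:trace}
\vartheta(g_k)-\tfrac12(\vartheta\log J)\,g_k=\sum_lS_{lk}\,g_l\ \text{ for all }k
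\quad\Longrightarrow\quad \tr S=\tfrac12\,\vartheta\log\Theta .
\end{equation}

\emph{The action of $x_i$.} Write $x_iv_k=\sum_lX_{lk}v_l$. Applying $x_i$ to $v_1\wedge\dots\wedge v_e=\Delta\,\omega$ gives
\[
\tr X=\varphi_i-\delta_i\log\Delta .
\]
On the other hand, \eqref{eq:wkb2} and \eqref{eq:transfer} give
\[
\sum_lX_{lk}g_l=x_ig_k-\delta_i(g_k)+\tfrac12(\delta_i\log J)\,g_k+O(w_k-3).
\]
By Lemma~\ref{lem:orth}, the error term contributes $O(-3)$ to~$X_{kk}$. So \eqref{eq:trace} yields
\[
\tr X=\Tr(x_i)-\tfrac12\,\delta_i\log\Theta+O(-3).
\]
Comparing the two expressions, we get
\[
\delta_i\log\Psi=2\varphi_i-2\Tr(x_i)+O(-3).
\]
The component of weight $-1$ on the left is $\delta_i\log\psi$. On the right it is zero, because $\varphi_i$ is a polynomial and $\Tr(x_i)$ is homogeneous of weight~$1$. This holds for all~$i$, so $\psi\in\bC(\vs)$.

\emph{The action of $t_j$.} Write $t_jv_k=\sum_lT_{lk}v_l$. Applying $t_j$ to $\Delta\,\omega$ gives
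\[
\det T=c_j\,\frac{\Delta(\vy,\vs+\one_j)}{\Delta(\vy,\vs)}=c_j\bigl(1+\sigma_j\log\Delta+O(-4)\bigr).
\]
On the other hand, \eqref{eq:wkb3} and \eqref{eq:transfer} give $\sum_lT_{lk}g_l=F_j\,\bigl(g_k+\sum_lU_{lk}g_l\bigr)$, where $U_{lk}\in E$ and
\[
\sum_lU_{lk}g_l=\sigma_j(g_k)+\tfrac12\bigl(\sigma_j\log(F_j/J)\bigr)g_k+O(w_k-4).
\]
Lemma~\ref{lem:orth} shows that $U_{lk}=O(w_k-w_l-2)$. So the principal minors of $U$ of size at least two are $O(-4)$. Computing $\tr U$ by~\eqref{eq:trace}, we obtain
\[
\det T=\Nm(F_j)\Bigl(1+\tfrac12\,\sigma_j\log\Theta+\tfrac12\,\sigma_j\log\Nm F_j+O(-4)\Bigr).
\]
Comparing the two expressions, we get
\[
c_j=\Nm(F_j)\Bigl(1-\tfrac12\,\sigma_j\log\Psi+\tfrac12\,\sigma_j\log\Nm F_j+O(-4)\Bigr).
\]
Now insert~\eqref{eq:cj}. The first components give $\Nm F_j=\kappa_j\prod_k\ell_{jk}$, so that
\begin{equation}\label{eq:nj}
\wt c_j=e\,d_j\qquad\text{and}\qquad n_j=e\,d_j/2 .
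\end{equation}
After division by $\Nm F_j$, the components of weight $-2$ give
\[
\sigma_j\log\psi=\sum_{k=1}^{n_j}\frac{\ell_{jk}(\one_j)-2\alpha_{jk}}{\ell_{jk}(\vs)} .
\]

\emph{Conclusion.} As $\psi$ is a homogeneous element of $\bC(\vs)$, Euler's identity reads $\sum_js_j\,\sigma_j\log\psi=\frac12\wt\psi$. Evaluating it at $\vs=\one$ and using \eqref{eq:wtpsi}, we arrive at
\begin{equation}\label{eq:fuchs}
\wt\Delta-\sum_{k=1}^ew_k=\sum_{j=1}^r\sum_{k=1}^{n_j}\frac{\ell_{jk}(\one_j)-2\alpha_{jk}}{\ell_{jk}(\one)} .
\end{equation}
Each term on the right is at most $1$, because $\ell_{jk}$ has non-negative coefficients and $\alpha_{jk}>0$. By \eqref{eq:nj}, there are $e\,d_{\vF}/2$ terms. This proves~\eqref{eq:goal}.
\end{proof}

\begin{remark}
As an illustration, take $m=r=1$, $F_1=x^d$, and $Q=1$. Then $y\,x^{ds+k}=(ds+k)x^{ds+k-1}+x^{ds+k+1}$. So $N$ has the basis $x^{ds},x^{ds+1}$, with $\Delta=1$ and $c_1=\prod_{k=1}^d(ds+k)$. Formula \eqref{eq:fuchs} becomes $0-1=\sum_{k=1}^d(d-2k)/d$.
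\end{remark}

\section{Bounds for the functional equation and the annihilator}\label{sec:bounds}

In this section we apply Theorem~\ref{thm:det} to obtain our main result.

\begin{theorem}\label{thm:main}
Let $K$ be a field of characteristic zero, and let $f\in K[x_1,\dots,x_n]$ have degree $d\geq1$. Put $\Omega:=21(d+2)^{2n+2}$.
\begin{enumerate}
\item There is $P\in\bW_n(K)[s]$ with $Pf^{s+1}=b_f(s)f^s$ and $\tdeg P\leq\Omega$. Moreover, $\deg b_f\leq\frac12\,d\,(d+2)^{n+1}$.
\item The left ideal $\Ann f^s$ is generated by operators of total degree at most~$\Omega$.
\end{enumerate}
\end{theorem}

The formation of $b_f$ and of $\Ann f^s$ commutes with field extensions, and so does the solvability of linear systems. Hence each assertion holds over $K$ if and only if it holds over a given extension of~$K$. The field generated by the coefficients of $f$ embeds into~$\bC$, so we assume $K=\bC$ in the proof.

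We use Section~\ref{sec:det} with $m=n+1$, $r=2$, and
\[
F_1:=x_m,\qquad F_2:=F:=x_m^d\,f(x_1/x_m,\dots,x_n/x_m).
\]
We write $\beta$ for $s_1$ and $s$ for~$s_2$, and we put
\[
u_0:=x_m^\beta F^s=\Fs,\qquad u_1:=x_m^\beta F^{s+1}=t_2u_0 .
\]
The generic exponent $\beta$ will separate the roots of $b_f$ from those that come from the hyperplane at infinity. We now make $\beta$ a scalar. Let $K':=\bC(\beta)$, and let $\cA'$, $R'$, $M'$, $N'$ be obtained from $\cA$, $R$, $M$, $N$ by inverting the non-zero elements of $\bC[\beta]$. Thus $\cA'=\bW_m(K')[s]$ and $R'=K'[\vy,s]$. Total degrees are taken over~$K'$, while weights keep their meaning from Section~\ref{sec:det}. In particular, $\tdeg\rho\leq\wt\rho$ for $\rho\in R$.

Set $e_0:=(d+2)^{n+1}$ and $\Lambda:=\lfloor5e_0^2/4\rfloor$. We have $d_{\vF}=d+1$, $e\leq e_0$, and $6d-2\leq e_0$. Hence
\begin{equation}\label{eq:Lambda}
e(e-1+d)+e\,d_{\vF}/2=e\Bigl(e+\frac{3d-1}2\Bigr)\leq\frac54\,e_0^2 .
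\end{equation}

\subsection{Bounds for membership}

Let $v$ be $u_0$ or $u_1$. Put $c:=1$ in the first case and $c:=c_2$ in the second. By Lemma~\ref{lem:omega}, $c$ lies in $K'[s]$ and is a greatest common divisor in $R'$ of the values of the normalized determinant on $(\cA'v)^e$. For each tuple $I=(a_1,\dots,a_e)$ of exponents with $|a_k|\leq e-1$, put
\[
\Delta_I:=[\vx^{a_1}v,\dots,\vx^{a_e}v]\,/\,c\ \in R' .
\]
Theorem~\ref{thm:det} and \eqref{eq:Lambda} give $\tdeg\Delta_I\leq\Lambda$.

By the \emph{$\vy$-coefficients} of $\rho=\sum_\gamma\rho_\gamma(s)\vy^\gamma\in R'$ we mean the polynomials $\rho_\gamma\in K'[s]$. Taylor's formula expresses them as
\begin{equation}\label{eq:taylor}
\rho_\gamma=\frac1{\gamma!}\sum_\mu\frac{(-\vy)^\mu}{\mu!}\,\frac{\partial^{|\gamma+\mu|}\rho}{\partial\vy^{\gamma+\mu}} .
\end{equation}
By \eqref{eq:comm}, a two-sided ideal of $\cA'$ that contains $\rho$ therefore contains all its $\vy$-coefficients.

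\begin{lemma}\label{lem:unit}
The $\vy$-coefficients of all the $\Delta_I$ together generate the unit ideal of $K'[s]$.
\end{lemma}

\begin{proof}
Let $\pi\in K'[s]$ be irreducible, and let $\mathfrak p=\pi R'$. We must find $I$ such that $\pi$ does not divide~$\Delta_I$. The module $(\cA'v)_{\mathfrak p}$ is finitely generated and torsion-free of rank $e$ over the discrete valuation ring $R'_{\mathfrak p}$, hence free. Its reduction $Y$ modulo $\pi$ has dimension $e$ over the residue field. The $x_i$ act on~$Y$, because $\pi$ is central.

Let $Y_k$ be the span of the classes of the $\vx^av$ with $|a|\leq k$. These subspaces exhaust~$Y$, and $Y_0\neq0$. If $Y_k=Y_{k+1}$, then $Y_k$ is stable under all $x_i$ by~\eqref{eq:comm}, so $Y_k=Y$. Counting dimensions gives $Y_{e-1}=Y$.

Choose $I$ so that the $\vx^{a_k}v$ give a basis of~$Y$. By Nakayama's lemma, they form a basis of $(\cA'v)_{\mathfrak p}$. Their determinant then generates $cR'_{\mathfrak p}$, so $\Delta_I$ is a unit in~$R'_{\mathfrak p}$.
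\end{proof}

Let $\cP(p,h)$ be the $K'$-vector space of operators $\sum_{|a|\leq h}\rho_a\vx^a$, with $\rho_a\in R'$, whose total degree is at most~$p$. By~\eqref{eq:comm}, left multiplication by $x_i$, $y_i$, or $s$ maps $\cP(p,h)$ into $\cP(p+1,h+1)$.

\begin{proposition}\label{prop:member}
Let $p\in\bN$ and $u\in N\cap\cA'v$ with $\wt u\leq p$. Then $u=Pv$ for some $P\in\cP(p+4\Lambda,4\Lambda)$.
\end{proposition}

\begin{proof}
Say that $\rho\in R'$ has \emph{cost at most $C$} if $\rho u\in\cP(p+C,C)\,v$ for all $p$ and $u$ as in the statement. We must show that $1$ has cost at most~$4\Lambda$.

If $\Delta_I\neq0$, then Cramer's rule gives
\begin{equation}\label{eq:cramer}
\Delta_I\,u=\sum_{k=1}^e\rho_k\,\vx^{a_k}v,\qquad \rho_k:=[\vx^{a_1}v,\dots,u,\dots,\vx^{a_e}v]\,/\,c,
\end{equation}
with $u$ in position~$k$. Since $u\in\cA'v$, we have $\rho_k\in R'$. Since $u\in N$, Theorem~\ref{thm:det} and \eqref{eq:Lambda} give $\tdeg\rho_k+|a_k|\leq p+\Lambda$. So every $\Delta_I$ has cost at most~$\Lambda$.

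The elements of cost at most $C$ form a $K'$-vector space. If $\rho$ is one of them, then $y_i\rho$ and $s\rho$ have cost at most $C+1$. So does $\partial\rho/\partial y_i$, because
\[
(\partial\rho/\partial y_i)\,u=\rho\,(x_iu)-x_i\,(\rho u)
\]
and $x_iu$ is an element of $N\cap\cA'v$ of weight at most $p+1$. By \eqref{eq:taylor}, the $\vy$-coefficients of the $\Delta_I$ thus have cost at most~$3\Lambda$. By Lemmas \ref{lem:unit} and~\ref{lem:bezout}, the element $1$ is a combination of them with multipliers in $K'[s]$ of degree at most~$\Lambda$.
\end{proof}

\subsection{Removing the homogenizing variable}

Let $M'_\nu$ be the $\vx$-homogeneous part of $M'$ of degree~$\nu$. Setting $x_m=1$ defines a map
\[
\ev\colon M'\to K'[x_1,\dots,x_n,s,1/f]\,f^s,\qquad g\,u_0\mapsto g|_{x_m=1}\,f^s ,
\]
which is bijective on each~$M'_\nu$.

\begin{lemma}\label{lem:dehom}
Let $P\in\cA'$ be $\vx$-homogeneous and let $\nu\in\bZ$. There is a unique $P^{[\nu]}\in\bW_n(K')[s]$ such that $\ev(Pu)=P^{[\nu]}\ev(u)$ for all $u\in M'_\nu$. It satisfies $\tdeg P^{[\nu]}\leq2\tdeg P$. If $\tilde P$ is $\vx$-homogeneous of degree~$\mu$, then $(P\tilde P)^{[\nu]}=P^{[\nu+\mu]}\tilde P^{[\nu]}$.
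\end{lemma}

\begin{proof}
The generators $s$, $x_i$, and $D_i$ with $i\leq n$ correspond to themselves, and $x_m$ corresponds to~$1$. By Euler's identity, $D_m^{[\nu]}=\nu+\beta+ds-\sum_{i\leq n}x_iD_i$. Composition gives existence and the degree bound. Uniqueness holds because the target module is faithful, and it implies the product rule.
\end{proof}

\begin{lemma}\label{lem:generic}
For each $k\in\bN$, there is a polynomial $q\in K'[s]$ with no root in $\bC$ such that $q\,x_m^{-k}u_1\in\cA'u_1$.
\end{lemma}

\begin{proof}
Fix $z\in\bC$, and let a subscript $z$ denote localization at the prime $(s-z)$ of $K'[s]$. For large $l$, the polynomial $b_{\vF}(\beta-l,s-l)$ does not vanish at $s=z$. Indeed, a factor that involves $\beta$ never vanishes there, and any other factor vanishes for at most one~$l$. By \eqref{eq:shifted}, $M'_z$ is then a cyclic module over the left Noetherian ring~$\cA'_z$.

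Hence the increasing chain of submodules $Z_l:=\cA'_z\,x_m^{-l}u_1$ stabilizes. The substitution $\beta\mapsto\beta+1$ fixes $s-z$, so $t_1$ extends to a bijection of~$M'_z$, and it maps $Z_{l+1}$ onto~$Z_l$. Therefore all the $Z_l$ are equal.

Thus the ideal $\{q\in K'[s]\mid q\,x_m^{-k}u_1\in\cA'u_1\}$ is not contained in $(s-z)$ for any $z\in\bC$. Take $q$ to be its generator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Take $v=u_1$. Let $B$ generate the ideal of all polynomials in $K'[s]$ that map $u_0$ into $\cA'u_1$. Normalize $B$ to be primitive in $\bC[\beta][s]$.

We first bound~$B$. By Cramer's rule, each $c_2\Delta_I$ annihilates $N'/\cA'u_1$. The annihilator of this $\cA'$-module is a two-sided ideal, so it contains $c_2$ by \eqref{eq:taylor} and Lemma~\ref{lem:unit}. By Gauss's lemma, $B$ divides $c_2$ in $\bC[\beta,s]$. Now \eqref{eq:nj} gives
\[
\wt B\leq ed\qquad\text{and}\qquad\deg_sB\leq ed/2 .
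\]

Next we compare $B$ with~$b_f$. Write any functional equation for $b_f$ with the derivations on the left:
\[
b_ff^s=\sum_{\gamma,a\in\bN^n}p_{\gamma,a}(s)\,\vD^\gamma\vx^af^{s+1}.
\]
Then
\[
b_f\,u_0=\sum_{\gamma,a\in\bN^n}p_{\gamma,a}(s)\,\vD^\gamma\vx^a\,x_m^{|\gamma|-|a|-d}\,u_1,
\]
because both sides lie in $M'_0$ and have the same image under~$\ev$. By Lemma~\ref{lem:generic}, $B$ divides $q\,b_f$ in $K'[s]$ for some $q$ with no root in~$\bC$.

Proposition~\ref{prop:member}, applied to $u=Bu_0$, gives $Bu_0=\tilde Pu_1$ with $\tdeg\tilde P\leq ed+4\Lambda$. We may replace $\tilde P$ by its $\vx$-homogeneous part of degree~$-d$. Lemma~\ref{lem:dehom} then gives $Bf^s=\tilde P^{[d]}f^{s+1}$. Multiply by a non-zero $h\in\bC[\beta]$ that clears the denominators, write $hB=\sum_i\beta^iB_i(s)$, and extract the coefficients of the powers of~$\beta$. We get operators $P_i\in\bW_n(\bC)[s]$ with
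\[
B_i(s)f^s=P_if^{s+1},\qquad\tdeg P_i\leq2ed+8\Lambda,\qquad\deg B_i\leq ed/2 .
\]

Let $g\in\bC[s]$ be the monic greatest common divisor of the~$B_i$. By Definition~\ref{def:bs}, $b_f$ divides~$g$. Conversely, $g$ divides $B$ in $K'[s]$, hence it divides $q\,b_f$. It is coprime to $q$, because all its roots lie in~$\bC$. So $g=b_f$, and in particular $\deg b_f\leq e_0d/2$.

By Lemma~\ref{lem:bezout}, $b_f=\sum_ia_iB_i$ with $\deg a_i\leq ed/2$. The operator $P:=\sum_ia_iP_i$ satisfies $Pf^{s+1}=b_ff^s$ and
\[
\tdeg P\leq\tfrac52\,ed+8\Lambda\leq11\,e_0^2\leq\Omega.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Take $v=u_0$. Let $\mathfrak J\subseteq\cA'$ be the left ideal generated by the annihilators of $u_0$ of total degree at most $8\Lambda+1$. We first show that the kernel $Z$ of $\cA'/\mathfrak J\to N'$ is zero.

For $|a|=4\Lambda+1$, apply Proposition~\ref{prop:member} to $\vx^au_0$. It shows that $\vx^a$ is congruent modulo $\mathfrak J$ to an element of $\cP(8\Lambda+1,4\Lambda)$. So the $R'$-span of the classes of the $\vx^a$ with $|a|\leq4\Lambda$ is stable under all~$x_i$. It contains $1$, hence it is all of $\cA'/\mathfrak J$.

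Let $\Delta_I\neq0$. For $|a|\leq4\Lambda$, relation \eqref{eq:cramer} with $u=\vx^au_0$ gives an annihilator $\Delta_I\vx^a-\sum_k\rho_k\vx^{a_k}$ of~$u_0$. Its total degree is at most~$5\Lambda$, so it lies in~$\mathfrak J$. Hence $\Delta_I$ maps $\cA'/\mathfrak J$ into the $R'$-span of the classes of $\vx^{a_1},\dots,\vx^{a_e}$. This span meets $Z$ trivially, because the $\vx^{a_k}u_0$ are linearly independent. Thus $\Delta_IZ=0$ for all~$I$. The annihilator of $Z$ is a two-sided ideal, so it contains $1$ by \eqref{eq:taylor} and Lemma~\ref{lem:unit}. Therefore $Z=0$.

The annihilator of $u_0$ in $\cA'$ is thus generated by $\vx$-homogeneous operators $P_1,\dots,P_l$ of total degree at most $8\Lambda+1$. Each $P_i^{[0]}$ annihilates~$f^s$.

Conversely, let $P\in\bW_n(K')[s]$ annihilate~$f^s$. Multiplying its monomials by suitable powers of $x_m$ gives an $\vx$-homogeneous $\tilde P\in\cA'$ with $\tilde P^{[0]}=P$. Then $\tilde Pu_0=0$, so $\tilde P=\sum_iU_iP_i$ with $\vx$-homogeneous~$U_i$. By Lemma~\ref{lem:dehom}, $P$ lies in the left ideal generated by the~$P_i^{[0]}$.

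Finally, clear the denominators of the $P_i^{[0]}$ and extract the coefficients of the powers of~$\beta$. The resulting operators lie in $\Ann f^s\subseteq\bW_n(\bC)[s]$. They generate it after extension of scalars to~$K'$, hence also over~$\bC$. Their total degree is at most $16\Lambda+2\leq20e_0^2+2\leq\Omega$.
\end{proof}

\subsection{Complexity and a lower bound}

\begin{corollary}\label{cor:algo}
Given $f\in K[x_1,\dots,x_n]$ of degree $d\geq1$, a deterministic algorithm computes $b_f$, an operator $P$ with $Pf^{s+1}=b_ff^s$, and generators of $\Ann f^s$, using $(d+2)^{O(n^2)}$ arithmetic operations and zero tests in~$K$. If $f$ has integer coefficients of at most $\tau$ bits, then $(d+2)^{O(n^2)}\tau^{O(1)}$ bit operations suffice.
\end{corollary}

\begin{proof}
There are $(d+2)^{O(n^2)}$ monomials $\vx^a\vD^\gamma s^c$ of total degree at most~$\Omega$. Apply them to $f^{s}$ and $f^{s+1}$ by the rule
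\[
D_i(gf^{s-k})=\bigl(fD_i(g)+(s-k)\,g\,D_i(f)\bigr)f^{s-k-1}.
\]
Each result, and each $s^kf^s$ with $k\leq\Omega$, has the form $gf^{s-\Omega}$ with $g\in K[\vx,s]$ of degree at most $(d+1)(\Omega+1)$. In the integer case, the coefficients of $g$ have $(\Omega\tau)^{O(1)}$ bits.

For $k=0,1,\dots$, consider the linear system expressing $Pf^{s+1}=b(s)f^s$, with $\tdeg P\leq\Omega$ and $b$ monic of degree~$k$. By Theorem~\ref{thm:main}(1), the first solvable system occurs at $k=\deg b_f$, and every solution of it has $b=b_f$. By Theorem~\ref{thm:main}(2), a basis of the solutions of $Pf^s=0$ with $\tdeg P\leq\Omega$ generates $\Ann f^s$. All these systems have size $(d+2)^{O(n^2)}$, and Gaussian elimination has polynomial cost in both models.
\end{proof}

\begin{remark}
Corollary~\ref{cor:algo} extends to ideals. By a theorem of Musta\c{t}\u{a}~\cite{Mustata}, the Bernstein--Sato polynomial of a non-zero proper ideal $(f_1,\dots,f_r)$, in the sense of~\cite{BMS}, is $b_g(s)/(s+1)$, where $g=z_1f_1+\dots+z_rf_r$ for new variables~$z_j$. If all $f_j$ have degree at most~$d$, it can therefore be computed in $(d+3)^{O((n+r)^2)}$ arithmetic operations.
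\end{remark}

We end by showing that exponential growth in $n$ cannot be avoided. We use a classical formula (see~\cite{Yano}). Let $f$ have an isolated singularity and be weighted homogeneous of degree $1$ for positive weights $\lambda_1,\dots,\lambda_n$. Then the roots of $b_f(s)/(s+1)$ are the numbers $-\sum_i(a_i+1)\lambda_i$, where $\vx^a$ ranges over the monomials outside the Jacobian ideal of~$f$.

\begin{proposition}\label{prop:lower}
For all $n\geq1$ and $d\geq3$, there is $f\in\bZ[x_1,\dots,x_n]$ of degree at most $d$ such that $\deg b_f\geq(d-2)^n$. Every operator $P$ with $Pf^{s+1}=b_ff^s$ then has $\tdeg P\geq(d-2)^n$.
\end{proposition}

\begin{proof}
Put $q=d-1$ and $f=x_1^q+x_1x_2^q+\dots+x_{n-1}x_n^q$. At a critical point, the equations $x_iD_i(f)=0$, taken for $i=n,\dots,1$, force every monomial of $f$ to vanish. So $x_1=0$, and the equations $D_i(f)=0$ then give $x_2=\dots=x_n=0$. The singularity is thus isolated.

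The weights are $\lambda_1=1/q$ and $\lambda_{i+1}=(1-\lambda_i)/q$. By induction, $q^i\lambda_i$ is an integer coprime to~$q$. Hence the sums $\sum_ia_i\lambda_i$ with $0\leq a_i\leq q-2$ are pairwise distinct: if two tuples last differ at index~$i$, multiply the difference of the sums by $q^i$ and reduce modulo~$q$. The corresponding monomials lie outside the Jacobian ideal, which is contained in $(x_1^{q-1},\dots,x_n^{q-1})$. So $b_f$ has at least $(q-1)^n$ distinct roots.

For the last claim, the coefficient of $f^s$ in $Pf^{s+1}$ has degree at most $\tdeg P$ in~$s$.
\end{proof}

\begin{remark}
The gap between $(d-2)^n$ and $21(d+2)^{2n+2}$ remains open, as does the existence of an algorithm for $b_f$ of cost $(d+2)^{O(n)}$. We also do not treat Bernstein--Sato ideals of several polynomials. Theorem~\ref{thm:det} holds in that setting, but Lemma~\ref{lem:unit} uses that $K'[s]$ is a principal ideal domain.
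\end{remark}

\end{document}
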